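\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbf K}
\newcommand{\G}{\mathcal G}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\title{A derived Torelli theorem for generalized Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when the generalized Kummer varieties of two complex abelian surfaces have equivalent derived categories. In dimension $2n-2\geq4$, the answer involves the transcendental lattices of the surfaces and one sign for each prime dividing $n$. In particular, a $(1,d)$-polarized surface of Picard number one and its dual have derived equivalent generalized Kummer varieties exactly when $d$ is prime to $n$. Thus a question of Namikawa has, in general, a negative answer. The signs are detected by an integral computation in equivariant $K$-theory.
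\end{abstract}

\maketitle

\section{Introduction}

Given a class of smooth projective varieties, a basic problem is to decide which of them have equivalent derived categories. For K3 surfaces and abelian varieties, the work of Mukai, Orlov and Polishchuk gives an answer in terms of integral Hodge structures (see for instance~\cite{Or} and~\cite{BM}). Ploog~\cite{Pl} showed that a derived equivalence of surfaces induces one between their Hilbert schemes of points. Derived equivalent abelian surfaces even have isomorphic Kummer surfaces, by a theorem of Hosono, Lian, Oguiso and Yau~\cite{HLOY}.

Much less is known for the generalized Kummer variety $\Kum_{n-1}(A)$ of an abelian surface $A$, the fiber over $0$ of the summation map $A^{[n]}\to A$. Namikawa~\cite{Na} observed that the Kummer fourfolds of $A$ and of its dual $\widehat A$ have Hodge isometric second cohomology, but need not be birational. He asked whether they are derived equivalent. Magni~\cite{Ma} proved that $\Kum_{n-1}(A)$ and $\Kum_{n-1}(\widehat A)$ are derived equivalent when $n$ is odd and $A$ has a polarization of exponent prime to $n$. Yang constructed further equivalences by lifting them from the surfaces~\cite{Y1}, and studied their action on an extended Mukai lattice~\cite{Y2}, following Taelman~\cite{Ta} and Beckmann~\cite{Be}. In the other direction, Frei and Honigs~\cite{FH} found an obstruction for fourfolds over number fields. It comes from the Galois action, and does not apply over $\C$.

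This paper has two aims. The first is to solve the classification problem for all complex abelian surfaces and all $n\geq3$. Write $T(A)\subset H^2(A;\Z)$ for the transcendental lattice. The lattice $H^2(A;\Z)=\bigwedge^2H^1(A;\Z)$ has a canonical orientation, and we call an isometry \emph{proper} if it has determinant $1$ with respect to these orientations.

\begin{mainthm}
Let $A$ and $B$ be complex abelian surfaces, and let $n\geq3$. The following are equivalent.
\begin{enumerate}
\item There is a $\C$-linear exact equivalence $D^b(\Kum_{n-1}(A))\simeq D^b(\Kum_{n-1}(B))$.
\item There is a Hodge isometry $T(A)\to T(B)$ which, for every prime $p\mid n$, extends to a proper isometry $H^2(A;\Z_p)\to H^2(B;\Z_p)$.
\item There is a symplectic isomorphism $A\times\widehat A\to B\times\widehat B$ whose component $\widehat A\to B$ is divisible by $n$.
\end{enumerate}
\end{mainthm}

Here an isomorphism is \emph{symplectic} if it preserves the natural quadratic form on first homology. Condition (2) is easy to test. If $A$ has Picard number one and a primitive polarization of type $(1,d)$, it gives
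\[
D^b(\Kum_{n-1}(A))\simeq D^b(\Kum_{n-1}(\widehat A))\iff \gcd(n,d)=1 .
\]
So Namikawa's question has a negative answer for the very general $(1,3)$-polarized surface, and the analogue of Ploog's theorem fails for every $n\geq3$. The main new assertion is the necessity of (2) and (3). The implication (3)$\Rightarrow$(1) is in the line of~\cite{Ma} and~\cite{Y1}, and we include a proof that works for either parity of $n$.

Our second aim is to locate the obstruction, which neither the lattice $H^2$ nor the rational Hodge structure can see. It lies in the integral structure of odd topological $K$-theory. By the McKay correspondence, this is the equivariant $K$-theory of a torus under the reflection group $S_n$. We compute the part we need with induced Thom classes and the index pairing, in the spirit of the method that Lafont, Ortiz, Rahm and S\'anchez-Garc\'ia~\cite{LORS} used for hyperbolic reflection groups. They choose bases adapted to induction, splitting off the regular representation of each stabilizer, and then make a rational computation integral by exhibiting minors equal to $\pm1$. Our computation produces two cup product operators with elementary divisors $1$ and $n$, which an improper isometry would have to exchange. The resulting sign is a derived counterpart of the character that appears in the work of Markman~\cite{Mk} and Mongardi~\cite{Mo} on the monodromy of these varieties.

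The paper is organized as follows. Section~\ref{background} collects background material. The $K$-theory computation occupies Section~\ref{analysis}. In Section~\ref{necessity} we combine it with an argument on $p$-adic orthogonal groups to prove (1)$\Rightarrow$(2), and in Section~\ref{sufficiency} we prove (2)$\Rightarrow$(3)$\Rightarrow$(1). Section~\ref{explicit} expresses the answer to Namikawa's question in terms of line bundles on $A$.

\section{Background Material}\label{background}

Throughout, $n\geq3$ is fixed and $\Kum(A)=\Kum_{n-1}(A)$. A subscript $p$ on a lattice or a rational vector space denotes the tensor product with $\Z_p$.

\subsection{Abelian surfaces}
Let $H=\Z^4$, with basis $a_1,\dots,a_4$. We always identify $H^1(A;\Z)$ with $H$, in such a way that $a_1a_2a_3a_4$ is the class of a point. Complex tori with such a marking are parametrized by a simply connected space $\mathcal J\subset\mathfrak{sl}(H_\R)$ of complex structures, which is a single $SL(H_\R)$-orbit. We write $J_A$ for the complex structure of $A$. The second cohomology is the sum of three hyperbolic planes,
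\[
L=\textstyle\bigwedge^2H=U_1\oplus U_2\oplus U_3 ,
\]
where $U_1=\langle a_1a_2,a_3a_4\rangle$, $U_2=\langle a_1a_3,a_2a_4\rangle$, and $U_3$ is spanned by
\[
u=a_1a_4,\qquad u'=a_2a_3 .
\]
Determinants of isometries are computed in $L$. We put $q(x)=(x\cdot x)/2$, and
\[
d(A)=\gcd\{q(x): x\in\NS(A)\}.
\]

\subsection{Orthogonal groups}
For an isotropic vector $\sigma$ in a quadratic space, and $y\perp\sigma$, the \emph{Eichler transformation} is the isometry
\[
E(\sigma,y)x=x+(x\cdot\sigma)y-(x\cdot y)\sigma-q(y)(x\cdot\sigma)\sigma .
\]
It satisfies $E(\sigma,y+y')=E(\sigma,y)E(\sigma,y')$.

Let $\Omega$ be the image of $SL(H_p)=\Spin(L_p)$ in $O(L_p)$. It contains all $E(\sigma,y)$ with $\sigma,y\in L_p$, and is transitive on primitive isotropic vectors. The isometries of a hyperbolic plane realize all determinants and spinor norms, so
\begin{equation}\label{cosets}
O(L_p)=\Omega\cdot O(U_3\otimes\Z_p).
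\end{equation}
We also use Witt's theorem over $\Z_p$: an isometry between primitive sublattices of $L_p$ extends to $L_p$ (see~\cite[\S4]{Kn}).

An isometry $h$ of $(L/pL,q)$ is called proper if $1-h$ has even rank. This parity is the Dickson invariant. It is a homomorphism, and an isometry of $L_p$ is proper exactly when its reduction is. This holds for $p=2$ as well.

\begin{lemma}\label{improper}
The following are equivalent:
\begin{enumerate}
\item[(a)] $p\nmid d(A)$;
\item[(b)] some improper isometry of $L_p$ fixes $T(A)$ pointwise;
\item[(c)] some improper isometry of $L/pL$ fixes the image of $T(A)$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\in\NS(A)$ and $p\nmid q(x)$, the reflection in $x$ gives (b). Reduction gives (b)$\Rightarrow$(c). Let $h$ be as in (c). The image $I$ of $1-h$ is orthogonal to $T(A)$, so it lies in $\NS(A)/p$. The rule $[(1-h)x,y]=x\cdot y$ defines a nondegenerate bilinear form on $I$, with $[y,y]=q(y)$. As $\dim I$ is odd, this form is not alternating, and (a) follows.
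\end{proof}

\subsection{The Looijenga--Lunts--Verbitsky algebra}
Parallel transport over $\mathcal J$ identifies the cohomology of all the $\Kum(A)$. With the Beauville--Bogomolov form, $H^2(\Kum(A);\Z)=L\oplus\langle-2n\rangle$. Let
\[
W=H^2(\Kum(A);\Q)\oplus\Q\alpha\oplus\Q\beta=L_\Q\oplus W_0,
\]
where $\alpha,\beta$ are isotropic, orthogonal to $H^2$, and $\alpha\cdot\beta=-1$. Thus $\dim W=9$, and $W_0=L^\perp$ has dimension $3$. Write $x\wedge y\in\so(W)$ for the map $z\mapsto(x\cdot z)y-(y\cdot z)x$.

By Looijenga--Lunts~\cite{LL} and Verbitsky~\cite{Ve}, the Lefschetz operators and their duals generate a copy of $\so(W)$ acting on $H^*(\Kum(A);\Q)$. Cup product with $x\in H^2$ is the element $x\wedge\beta$. The Weil operator, which acts on $H^{a,b}$ by $i(a-b)$, is the element $J_A\in\mathfrak{sl}(H_\R)=\so(L_\R)$.

Let $\K\subset H^*(\Kum(A);\Q)$ be the image of topological $K$-theory, in both degrees, under the Mukai vector. Define $\G_p$ to be the group of those $g\in O(W_p)$ for which some automorphism $\tilde g$ of $\K_p$ satisfies
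\[
\tilde g\circ(x\wedge y)\circ\tilde g^{-1}=gx\wedge gy\qquad(x,y\in W_p).
\]
Since $\dim W$ is odd, we have $\operatorname{Aut}(\so(W))=SO(W)$ and $O(W)=\{\pm1\}\times SO(W)$. It follows that $\G_p$ is compact. It contains the monodromy action of $SL(H)$, and hence its closure $\Omega$, acting trivially on $W_0$.

\begin{prop}\label{taelman}
An equivalence $D^b(\Kum(A))\simeq D^b(\Kum(B))$ yields $g\in O(W)$ such that $gJ_Ag^{-1}=J_B$, and $g\in\G_p$ for every prime $p$.
\end{prop}

\begin{proof}
The induced map on rational cohomology preserves $\K$ and intertwines the Weil operators. By Taelman~\cite[Theorem A]{Ta}, it normalizes $\so(W)$. So it acts on this Lie algebra through an element $g\in SO(W)$.
\end{proof}

\subsection{Equivariant $K$-theory}
Let $\Lambda=\{z\in\Z^n:\sum z_i=0\}$, let $P=\Lambda_\Q$ be the reflection representation of $S_n$, and let $X=A\otimes\Lambda\subset A^n$. The theorems of Bridgeland--King--Reid~\cite{BKR} and Haiman~\cite{Ha} give an equivalence
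\begin{equation}\label{mckay}
D^b(\Kum(A))\simeq D^b_{S_n}(X);
\end{equation}
see~\cite{Ma} for this case. It induces an isomorphism of topological $K$-groups~\cite[\S10]{BKR}, so we may identify $\K$ with $K^*_{S_n}(X)$ modulo torsion. The equivariant Chern character is an isomorphism
\begin{equation}\label{chern}
(\ch_w)\colon\K\otimes\C\longrightarrow\bigoplus_{[w]}H^*(X^w;\C)^{Z(w)},
\end{equation}
where $[w]$ runs over the conjugacy classes of $S_n$ and $Z(w)$ is the centralizer. Each component of $X^w$ has rational cohomology $\bigwedge(H\otimes P^w)$.

\begin{lemma}\label{compatible}
Under \eqref{chern}, the subalgebra $\so(L_\Q)=\mathfrak{sl}(H_\Q)$ acts through its action on $H$, and cup product with $x\in L$ is multiplication by $\sum_i\mathrm{pr}_i^*x$.
\end{lemma}

\begin{proof}
The kernel of \eqref{mckay} is the structure sheaf of the reduced fiber product over $X/S_n$. These sheaves form a flat family over $\mathcal J$, so the identification \eqref{chern} does not depend on the complex structure. When $A$ is projective, it is given by algebraic correspondences, so it commutes with $J_A$. It also commutes with line bundles pulled back from $X/S_n$, and so with cup product by $\NS(A)$. As the projective surface $A$ varies, the $J_A$ span $\mathfrak{sl}(H_\R)$ and the $\NS(A)$ span $L_\Q$.
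\end{proof}

\section{Analyzing the equivariant $K$-theory of $X$}\label{analysis}

Let $M\subset\K_\Q$ be the subspace on which $\diag(1,0,0,-1)$ and $\diag(0,1,-1,0)$ act by $n-2$ and $n-3$ respectively. These two elements of $\mathfrak{sl}(H_\Q)$ span $\so(U_1)\oplus\so(U_2)$. Let $M_\pm$ be the lattice of elements of $M\cap\K$ on which $\diag(1,-1,-1,1)\in\so(U_3)$ acts by $\pm1$.

\begin{thm}\label{bases}
The lattices $M_\pm$ span $M$, and have bases $x_\pm,y_\pm$ in which the cup products with $u$ and $u'$ are given by
\[
u\,x_-=x_+,\qquad u\,y_-=0,\qquad u'x_+=0,\qquad u'y_+=n\,y_- .
\]
\end{thm}

The proof takes up the next three subsections. We first record the consequence that we need.

\begin{cor}\label{noflip}
Let $p\mid n$. If $g\in\G_p$ preserves $L_p$, then its restriction to $L_p$ is proper.
\end{cor}

\begin{proof}
The algebra $\so(U_3\oplus W_0)$ preserves $M$. Being nontrivial and four-dimensional, $M$ is its spin representation. Hence $M_+\otimes\Q$ and $M_-\otimes\Q$ are copies of the two-dimensional irreducible module of $\so(W_0)\cong\mathfrak{sl}_2$. Up to a scalar there is just one nonzero equivariant map $\rho\colon W_0\to\operatorname{End}(M_-\otimes\Q)$. Its values are traceless, and $\det\rho(z)$ is a nonzero constant times $q(z)$. So there are a module isomorphism $j\colon M_-\otimes\Q\to M_+\otimes\Q$ and a scalar $\kappa$ such that, for $z\in W_0$,
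\[
u\wedge z=j\rho(z)\ \text{ on }M_-,\qquad u'\wedge z=\kappa\rho(z)j^{-1}\ \text{ on }M_+ .
\]

Take $z=\beta$ and apply Theorem~\ref{bases}. The nilpotent map $\rho(\beta)$ kills $y_-$, and we scale $\rho$ so that $\rho(\beta)x_-=y_-$. Then $jy_-=x_+$. If $jx_-=cy_++c'x_+$, the relation $u'y_+=ny_-$ gives $\kappa=nc$. In the bases of the theorem we have $\det j=\pm c$, and therefore
\begin{equation}\label{dets}
\det(u\wedge z|_{M_-})=\pm c\det\rho(z),\qquad
\det(u'\wedge z|_{M_+})=\pm n^2c\det\rho(z).
\end{equation}

Now suppose that $g$ is improper on $L_p$. By \eqref{cosets}, we may assume that it fixes $U_1\oplus U_2$ pointwise. It then sends $u$ to a unit multiple of $u'$, and $\tilde g$ exchanges the lattices $M_\pm\otimes\Z_p$. It follows that $\det(u\wedge z|_{M_-})$ and $\det(u'\wedge gz|_{M_+})$ have the same $p$-adic valuation. Since $q(gz)=q(z)$, this contradicts \eqref{dets} for any $z$ with $q(z)\neq0$.
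\end{proof}

\subsection{Analysis over $\Q$}
Grade $\bigwedge(H\otimes P^w)$ by the degrees $(m_1,\dots,m_4)$ in $a_1,\dots,a_4$. The corresponding summand is $\bigotimes_i\bigwedge^{m_i}P^w$. By Lemma~\ref{compatible}, $M$ is defined by
\[
m_1-m_4=n-2,\qquad m_2-m_3=n-3 .
\]
This forces $\dim P^w\geq n-2$, so only the identity and the reflection $s=(1\,2)$ contribute.

For $w=1$, we use $\bigwedge^{n-1-k}P\cong\bigwedge^kP\otimes\mathrm{sgn}$. The pair $(m_1,m_4)$ is $(n-1,1)$ or $(n-2,0)$, and contributes $P\otimes\mathrm{sgn}$. The pair $(m_2,m_3)$ is $(n-1,2)$, $(n-2,1)$ or $(n-3,0)$, and contributes the sign twist of $\bigwedge^2P$, $P\otimes P$ or $\bigwedge^2P$ respectively. For $n\geq3$, the representation $P$ occurs once in $P\otimes P$ and does not occur in $\bigwedge^2P$.

For $w=s$, the torus $X^s$ is connected, and $P^s$ is the permutation representation of $S_{n-2}$. We have $(m_1,m_4)=(n-2,0)$, and $(m_2,m_3)$ is $(n-2,1)$ or $(n-3,0)$. Each case gives a copy of $P^s$, which has one invariant line.

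So $M$ is the sum of four lines, with the following multidegrees:
\begin{equation}\label{lines}
\begin{array}{c|cc}
 & w=1 & w=s\\ \hline
M_+\otimes\Q & (n-1,n-2,1,1) & (n-2,n-3,0,0)\\
M_-\otimes\Q & (n-2,n-2,1,0) & (n-2,n-2,1,0)
\end{array}
\end{equation}

\subsection{Bases adapted to induction}
We may take $A$ to be a product of elliptic curves, with first cohomology spanned by $a_1,a_2$ and by $a_3,a_4$. Then $X=\T^4$, where $\T=\Lambda_\R/\Lambda$ and the $i$-th factor corresponds to $a_i$. The coordinates $z_1,\dots,z_n$ of $\T$ also denote classes in $H^1(\T)$. For $\ell\in\Lambda$, let $\langle\ell\rangle\subset\T$ be the corresponding circle. We will use
\[
\ell_1=e_1-e_2,\quad \ell_2=e_2-e_3,\quad \ell_3=e_1+e_2-2e_3,\quad \ell_4=(1,\dots,1,1-n).
\]

Let $\Gamma\leq S_n$, and let $C\subset X$ be a $\Gamma$-invariant subtorus whose normal representation is the sum of a complex representation and a trivial one. Its Thom class gives an element $[C]\in K^*_\Gamma(X)$, and $\ch_1[C]$ is the Poincar\'e dual of $C$. Table~\ref{classes} defines seven classes of the form $\Ind_\Gamma^{S_n}[C]$.

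\begin{table}[ht]
\[
\begin{array}{c|c|l}
\text{class}&\Gamma&C\\ \hline
x_-&1&\langle\ell_1\rangle\times\langle\ell_2\rangle\times\{z_1=0\}\times\T\\
x_+&1&0\times\langle\ell_2\rangle\times\{z_1=0\}\times\{z_1=z_2\}\\
y_+&\langle s\rangle&0\times\langle\ell_3\rangle\times\T\times\T\\
y_-&\langle s\rangle&0\times0\times\{z_3=0\}\times\T\\ \hline
t_0&S_2\times S_{n-2}&\T\times\{z_1+z_2=0\}\times\langle\ell_1\rangle\times\langle\ell_1\rangle\\
t_+&S_{n-1}&\T\times\{z_n=0\}\times0\times0\\
t_-&S_{n-1}&\T\times\T\times\langle\ell_4\rangle\times0
\end{array}
\]
\caption{Four basis classes and three test classes.}\label{classes}
\end{table}

For $y_\pm$ and $t_\pm$, a transposition $w\in\Gamma$ acts by $-1$ on exactly one complex normal line. So $\ch_w[C]$ is \emph{twice} the Poincar\'e dual of $C^w$ in $X^w$. Induction is computed by the usual formula for induced characters. In particular $\ch_sy_\pm$ is the sum of the $S_{n-2}$-translates of $\ch_s[C]$.

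The classes $x_\pm$ play the role of the regular representation: their only nonzero component is $\ch_1$. On the other hand,
\[
\ch_1y_\pm=\ch_1t_\pm=0,
\]
because each of these is an invariant vector in a summand isomorphic to $P$. Comparing multidegrees with \eqref{lines}, we see that $x_\pm,y_\pm\in M_\pm$. By Lemma~\ref{compatible}, cup products with $u$ and $u'$ preserve $M$ and each summand of \eqref{chern}. So \eqref{lines} also gives $uy_-=ux_+=u'x_+=0$.

For $\ell\in\Lambda$, let $\ell^\flat\in H^1(\T)$ be the scalar product with $\ell$. Multiplication by $u$ turns a circle $\langle\ell\rangle$ in the first factor into a point, and multiplies the fourth factor by $\pm\ell^\flat$. As $\ell_1^\flat=z_1-z_2$, we get $ux_-=\pm x_+$.

Multiplication by $u'$ acts in the same way on the second and third factors. Thus $\ch_s(u'y_+)$ is obtained from $\pm\ch_sy_-$ by replacing $z_3$ with
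\[
\ell_3^\flat=z_1+z_2-2z_3=-(z_3+\dots+z_n)-2z_3
\]
before summing over $S_{n-2}$. The classes $z_3,\dots,z_n$ all have the same sum of translates, so $u'y_+=\pm ny_-$. After adjusting signs, the relations of Theorem~\ref{bases} hold.

\subsection{Analysis over $\Z$}
It remains to show that $x_\pm,y_\pm$ form bases. For $a,b\in K^1_{S_n}(X)$, let $\langle a,b\rangle\in\Z$ be the multiplicity of the trivial representation in the equivariant index of $ab$. As $M_\pm$ has rank two, it suffices to find two classes whose matrix of pairings with $x_\pm,y_\pm$ has determinant $\pm1$.

By Frobenius reciprocity, $\langle x_\pm,t\rangle$ is the integral of $\ch_1t$ over the relevant subtorus. Hence $x_+$ and $x_-$ pair to zero with $t_+$ and $t_-$. The class $\ch_1t_0$ is a sum over pairs $i<j$, and
\[
\pm\langle x_+,t_0\rangle=\sum_{i<j}(z_i+z_j)(\ell_2)\cdot z_1(e_i-e_j)\cdot(z_1-z_2)(e_i-e_j)=2-1=1,
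\]
since only the pairs $(1,2)$ and $(1,3)$ contribute. The class $t_0'=(e^u-1)t_0$ is integral, because $e^u$ is the Chern character of an equivariant line bundle. We have $\langle x_-,t_0'\rangle=\langle x_+,t_0\rangle=\pm1$.

The element $s$ acts by $-1$ on the normal bundle of $X^s$, which is trivial of complex rank two. So Frobenius reciprocity and the Lefschetz formula give
\[
\bigl\langle\Ind_{\langle s\rangle}^{S_n}[C],t\bigr\rangle=\frac18\int_{X^s}\ch_s[C]\,\ch_st\qquad\text{when }\ch_1t=0 .
\]
The cosets of $S_{n-1}$ fixed by $s$ correspond to the indices $j\geq3$. Summing over them, we find that $\ch_st_+$ is twice the class with $z_3+\dots+z_n$ in the second factor and points in the last two. Likewise, $\ch_st_-$ is twice the class with the loop $\ell=(n-2,n-2,-2,\dots,-2)$ in the third factor and a point in the last. Since $(z_3+\dots+z_n)(\ell_3)=-2$ and $z_3(\ell)=-2$, both $\langle y_+,t_+\rangle$ and $\langle y_-,t_-\rangle$ have absolute value $\frac18\cdot2\cdot2\cdot2=1$.

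Thus the pairing matrices of $(x_+,y_+)$ with $(t_0,t_+)$, and of $(x_-,y_-)$ with $(t_0',t_-)$, are triangular with diagonal entries $\pm1$. This proves Theorem~\ref{bases}.\qed

\section{Necessity -- the lattice argument}\label{necessity}

A derived equivalence need not preserve $L$. The next result extends Corollary~\ref{noflip} to the whole of $\G_p$.

\begin{thm}\label{lattice}
For each prime $p$, the group $\G_p$ preserves a finitely generated module $L_p\oplus N$, with $N\subset W_0\otimes\Q_p$. If $p\mid n$, it also preserves $pL_p\oplus N$, and acts on the quotient $L/pL$ by proper isometries.
\end{thm}

\begin{cor}\label{onetwo}
In the Main Theorem, \textup{(1)} implies \textup{(2)}.
\end{cor}

\begin{proof}
The element $g$ of Proposition~\ref{taelman} restricts to a Hodge isometry $\phi\colon T(A)_\Q\to T(B)_\Q$. It preserves $L_p\oplus N$ for every $p$, so $\phi(T(A))=T(B)$. Let $p\mid n$, and extend $\phi$ to $\phi_p\in O(L_p)$ by Witt's theorem. Suppose that $\phi_p$ is improper. Since $g$ acts properly on $L/pL$, the isometry $g^{-1}\phi_p$ of $L/pL$ is improper, and it fixes the image of $T(A)$. Composing $\phi_p$ with an isometry as in Lemma~\ref{improper}(b) gives a proper extension.
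\end{proof}

We prove Theorem~\ref{lattice} in four steps. The manipulations of transvections in the second and third go back to Eichler.

\subsection{An invariant lattice}
Fix a primitive isotropic vector $\sigma\in L_p$. The set of scalar products of vectors in the orbit $\G_p\sigma$ is bounded. Choose $y\in L_p\cap\sigma^\perp$ with $q(y)=1$. For $v$ in the orbit,
\[
E(\sigma,y)v\cdot v=-(v\cdot\sigma)^2 .
\]
So this bounded set is stable under $t\mapsto-t^2$, and must lie in $\Z_p$. The span $\widetilde L$ of the orbit is therefore an invariant, finitely generated module on which $q$ is integral. It contains the unimodular lattice $L_p$, so it is an orthogonal sum $L_p\oplus N$.

\subsection{Eichler transformations in $\G_p$}
We claim that $E(\sigma,y)\in\G_p$ for every primitive isotropic $\sigma\in L_p$ and every $y\in\widetilde L\cap\sigma^\perp$. Let
\[
N_0=\{y\in N:E(\sigma,y)\in\G_p\}.
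\]
This is a closed subgroup, hence a submodule. Conjugation by $\Omega$ shows that it does not depend on $\sigma$. For $y\in\widetilde L\cap\sigma^\perp$, we have $E(\sigma,y)\in\G_p$ exactly when $y\in L_p\oplus N_0$. So we must show that $L'=gL_p$ lies in $L_p\oplus N_0$ for each $g\in\G_p$.

Let $h=E(v,w)$ with $v,w\in L'$. Then $h\in g\Omega g^{-1}\subset\G_p$. Write $L_p$ as a direct sum of two totally isotropic submodules of rank three. They contain primitive vectors $\sigma_1$ and $\sigma_2$ orthogonal to both $v$ and $w$, and $h$ fixes these. For $y\in L_p\cap\sigma_k^\perp$ we get
\[
E(\sigma_k,hy)=hE(\sigma_k,y)h^{-1}\in\G_p ,
\]
so $hy\in L_p\oplus N_0$. The vectors $\sigma_1,\sigma_2$ are independent modulo $p$, so their orthogonal complements span $L_p$. Hence $(h-1)L_p\subset L_p\oplus N_0$.

The unimodular lattices $L_p$ and $L'$ cannot be orthogonal modulo $p$, because $6+6>\dim W$. So there are $y\in L_p$ and an isotropic $v\in L'$ with $y\cdot v=1$. For every $w\in L'\cap v^\perp$, the vector
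\[
\theta(w)=(E(v,w)-1)y=w-(y\cdot w+q(w))v
\]
lies in $L_p\oplus N_0$. Now $\theta(w)+\theta(w')-\theta(w+w')=(w\cdot w')v$, and $L'\cap v^\perp$ is the sum of $\Z_pv$ and two hyperbolic planes. Taking $w\cdot w'=1$, we see that $L_p\oplus N_0$ contains $v$, and hence all of $L'\cap v^\perp$.

The sum of those two planes contains a primitive isotropic vector $w$ orthogonal to $y$, and we can repeat the argument with $v+w$ in place of $v$. The orthogonal complements of $v$ and $v+w$ in $L'$ span $L'$, which proves the claim.

\subsection{Reduction to the stabilizer of $L_p$}
Let $\mathcal E\subset\G_p$ be generated by the transformations just obtained, and let $g\in\G_p$. We claim that some element of $\mathcal Eg$ preserves each plane $U_i\otimes\Z_p$.

Suppose that $g$ preserves the first $i-1$ planes. Their orthogonal complement in $\widetilde L$ is $\Z_pe\oplus\Z_pf\oplus C$, where $e,f$ is a hyperbolic basis of $U_i$ and $C\perp U_i$. Write $ge=ae+bf+y$, with $y\in C$. If neither $a$ nor $b$ is a unit, the equation $ge\cdot gf=1$ shows that $y\cdot y'$ is a unit for some $y'\in C$. Applying $E(e,y')$ then makes $a$ a unit. So, up to the symmetry between $e$ and $f$, we may assume that $a$ is a unit. Applying $E(f,-y/a)$, we arrange that $ge=ae$. The $f$-coefficient of $gf$ is now a unit, so a transformation $E(e,y'')$ removes the $C$-component of $gf$ while fixing $e$. The claim follows by induction on $i$.

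\subsection{Completing the proof}
Let $p\mid n$. Suppose that $q(y)$ is a unit for some $y\in N$, and let $e,f$ be a hyperbolic basis of $U_3$. The element
\[
E(e,y)\,E(f,y/q(y))\,E(e,y)\in\G_p
\]
fixes $U_1\oplus U_2$, and sends $e$ to $-f/q(y)$ and $f$ to $-q(y)e$. This contradicts Corollary~\ref{noflip}. Therefore $q(N)\subset p\Z_p$, and $pL_p\oplus N$ is the preimage of the radical of $\widetilde L/p\widetilde L$. In particular it is invariant, and $\G_p$ acts by isometries on the quotient $(L/pL,q)$.

The transformations $E(\sigma,y)$ with $y\in N$ act trivially on this quotient, and the stabilizer of $L_p$ acts properly by Corollary~\ref{noflip}. By the previous step, these together generate $\G_p$. This proves Theorem~\ref{lattice}.\qed

\section{Sufficiency -- the geometric construction}\label{sufficiency}

\subsection{Symplectic isomorphisms}
Let $V=H^*\oplus H$, with the quadratic form $(\xi,a)\mapsto\xi(a)$. This is the first homology of $A\times\widehat A$, and the summand $H$ corresponds to $\widehat A$. A symplectic isomorphism $A\times\widehat A\to B\times\widehat B$ is thus an element
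\[
f=\begin{pmatrix}f_1&f_2\\ f_3&f_4\end{pmatrix}\in O(V),\qquad fJ_Af^{-1}=J_B,
\]
and $f_2$ is its component $\widehat A\to B$.

The group $\Spin=\Spin(V)$ acts on the Mukai lattice $S=\bigwedge^{\mathrm{even}}H=U\oplus L$. Here $U$ is spanned by the pure spinors $1$ and $\mathrm{pt}=a_1a_2a_3a_4$, whose annihilators in $V$ are $H^*$ and $H$. By triality, this action identifies $\Spin$ with $\Spin(S)$ (see~\cite{Mk}). For $R=\Z$ or $\Z_p$, an isometry of $V_R$ or $S_R$ lifts to $\Spin(R)$ exactly when its determinant and spinor norm are trivial.

\begin{prop}\label{twothree}
In the Main Theorem, \textup{(2)} implies \textup{(3)}.
\end{prop}

\begin{proof}
Let $\phi\colon T(A)\to T(B)$ be as in (2), with proper extensions $\phi_p$. The orthogonal complements of $T(A)$ and $T(B)$ in $S$ contain $U$, so $\phi$ extends to an isometry of $S$ by~\cite[\S1.14]{Ni}. After composing with an element of $O(U)$, we can lift it to $\gamma_0\in\Spin(\Z)$. Similarly, for $p\mid n$ and a suitable unit $\lambda$, the isometry $\diag(\lambda,\lambda^{-1})\oplus\phi_p$ of $S_p$ lifts to $\psi_p\in\Spin(\Z_p)$. This element preserves the line through $\mathrm{pt}$, and hence preserves $H_p\subset V_p$.

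The element $\psi_p\gamma_0^{-1}$ fixes $T(B)$, so it belongs to the spin group of $U\oplus\NS(B)$. This lattice is isotropic of rank at least three, so its spin group satisfies strong approximation~\cite{Kn}. We obtain $\gamma_1\in\Spin(\Z)$ which fixes $T(B)$ and is congruent to $\psi_p\gamma_0^{-1}$ modulo $n\Z_p$ for each $p\mid n$.

Put $\gamma=\gamma_1\gamma_0$. It extends $\phi$, and the operator $J_A$ on $S_\R$ vanishes on $T(A)^\perp$. So $\gamma J_A\gamma^{-1}=J_B$. Moreover $\gamma H\subset H+nV$. The action of $\gamma$ on $V$ is the required isomorphism.
\end{proof}

\begin{lemma}\label{odd}
If \textup{(3)} holds, then it holds for some $f$ such that $f_2$ or $f_4$ is an isogeny of odd degree.
\end{lemma}

\begin{proof}
The structures $J_A$ and $J_B$ are conjugate under $SL(H_\R)$, and the centralizer of $J_A$ in $O(V_\R)$ is the connected group $U(2,2)$. So $f$ lies in the identity component of $O(V_\R)$, and lifts to $\gamma\in\Spin(\Z)$. Write $\gamma(\mathrm{pt})=(r,l,m)$ and $\gamma(1)=(r',l',m')$, where $l,l'\in\NS(B)$.

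Two pure spinors pair nontrivially exactly when their annihilators are transverse. Applying this modulo $2$, we see that $f_2$ has odd degree if $r$ is odd, and $f_4$ has odd degree if $m$ is odd. If $r$ and $m$ are both even, then $l\cdot l'$ is odd, because $\gamma(\mathrm{pt})\cdot\gamma(1)=\pm1$. In that case replace $\gamma$ by $e^{l'}\gamma$. This does not change $f_2$, and it replaces $m$ by the odd number $m+l\cdot l'+rq(l')$.
\end{proof}

\subsection{An equivariant kernel}
We use three results.
\begin{itemize}
\item (Mukai~\cite[\S7]{Mu}) On an abelian variety, the simple semihomogeneous bundles with a given slope $\mu=c_1/\mathrm{rank}\in\NS_\Q$ form a single, nonempty $\Pic^0$-orbit. Their rank divides a power of the denominator of $\mu$.
\item (Orlov~\cite[\S4]{Or}) Let $F\colon X\times\widehat X\to Z\times\widehat Z$ be a symplectic isomorphism whose component $F_2\colon\widehat X\to Z$ is an isogeny. Then a simple semihomogeneous bundle on $X\times Z$ of slope
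\[
\mu=\begin{pmatrix}F_2^{-1}F_1&-F_2^{-1}\\ -\widehat F_2^{-1}&F_4F_2^{-1}\end{pmatrix}
\]
is the kernel of an equivalence $D^b(X)\simeq D^b(Z)$.
\item (Ploog~\cite{Pl}) If the kernel of an equivalence is linearized for the diagonal action of a finite group, then it induces an equivalence of the equivariant derived categories.
\end{itemize}

\begin{prop}\label{threeone}
In the Main Theorem, \textup{(3)} implies \textup{(1)}.
\end{prop}

\begin{proof}
Let $X=A\otimes\Lambda$ and $Y=B\otimes\Lambda$, and let $\iota\colon\Lambda\to\Lambda^*$ be given by the scalar product. For $n\geq3$ we have
\begin{equation}\label{homs}
\Hom_{S_n}(\Lambda,\Lambda^*)=\Z\iota,\qquad\Hom_{S_n}(\Lambda^*,\Lambda)=\Z\,n\iota^{-1}.
\end{equation}
Take $f$ as in Lemma~\ref{odd}. The upper right entries of $f$ and $f^{-1}$ are $f_2$ and $-\widehat f_2$, and both are divisible by $n$. Therefore
\[
F=\begin{pmatrix}f_1\otimes1&f_2\otimes\iota^{-1}\\ f_3\otimes\iota&f_4\otimes1\end{pmatrix}
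\]
is an $S_n$-equivariant symplectic isomorphism $X\times\widehat X\to Y\times\widehat Y$.

If $f_2$ has odd degree, put $Z=Y$. Otherwise put $Z=\widehat Y$, and compose $F$ with the standard symplectic isomorphism $Y\times\widehat Y\to\widehat Y\times Y$. In either case $F_2$ has odd degree. So the slope $\mu$ is $S_n$-invariant, and its simple semihomogeneous bundles have odd rank $r$.

The class $r\mu$ is represented by a line bundle $\mathcal L$ that is invariant under both $S_n$ and $-1$. Indeed, its mixed part is represented by a pullback of the Poincar\'e bundle. By \eqref{homs}, each of its other two parts has the form $c_1(\Theta)\otimes\iota$ or $c_1(\Theta)\otimes n\iota^{-1}$, for a symmetric line bundle $\Theta$ on a surface. These are represented by $\bigotimes_i\mathrm{pr}_i^*\Theta$ and $\bigotimes_{i<j}(\mathrm{pr}_i-\mathrm{pr}_j)^*\Theta$ respectively.

The simple semihomogeneous bundles of slope $\mu$ and determinant $\mathcal L$ form a torsor under a quotient of $\Pic^0[r]$. This group has odd order, so pullback by $-1$ fixes exactly one of these bundles. That bundle is then $S_n$-invariant. The obstruction to linearizing it lies in $H^2(S_n;\C^*)$, a group of order at most two. It is killed by $r$, since it is the class of the projective representation on the fiber at the origin. Hence it vanishes, and $D^b_{S_n}(X)\simeq D^b_{S_n}(Z)$.

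Finally, the Poincar\'e bundle gives $D^b_{S_n}(\widehat Y)\simeq D^b_{S_n}(Y)$, and we conclude by \eqref{mckay}.
\end{proof}

Corollary~\ref{onetwo} and Propositions~\ref{twothree} and~\ref{threeone} together establish the Main Theorem.

\section{The criterion from the geometry of $A$}\label{explicit}

By Riemann--Roch, $d(A)$ is the greatest common divisor of the Euler characteristics of the line bundles on $A$. It equals $d$ when $\NS(A)$ is generated by a polarization of type $(1,d)$.

Suppose first that $\gcd(n,d(A))=1$. By Witt's theorem and Lemma~\ref{improper}, every Hodge isometry $T(A)\to T(B)$ has a proper extension at each $p\mid n$. Such a Hodge isometry exists if and only if $D^b(A)\simeq D^b(B)$ (see~\cite[Theorem 5.1]{BM}).

Suppose next that a prime $p$ divides both $n$ and $d(A)$. Poincar\'e duality gives a Hodge isometry
\[
\delta\colon H^2(A;\Z)=\textstyle\bigwedge^2H\longrightarrow\bigwedge^2H^*=H^2(\widehat A;\Z).
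\]
In dual bases it is the Hodge star, so it has determinant $-1$, as Shioda~\cite{Sh} observed. The same holds for $-\delta$. By Lemma~\ref{improper}, neither $\delta|_{T(A)}$ nor $-\delta|_{T(A)}$ has a proper extension at $p$. So condition (2) fails for $B=\widehat A$, provided that $\pm1$ are the only Hodge isometries of $T(A)$.

This last condition holds whenever $T(A)$ has odd rank. Indeed, an isometry then has an eigenvalue $\pm1$, and the eigenspace is a substructure of the irreducible Hodge structure $T(A)_\Q$. We arrive at the following form of our result.

\begin{mainthm}[\bf explicit]
Let $A$ be a complex abelian surface, and let $n\geq3$.
\begin{enumerate}
\item[(a)] If $\gcd(n,d(A))=1$, then $\Kum_{n-1}(A)$ and $\Kum_{n-1}(B)$ are derived equivalent if and only if the abelian surfaces $A$ and $B$ are. In particular they are derived equivalent for $B=\widehat A$.
\item[(b)] If $\gcd(n,d(A))>1$ and the only Hodge isometries of $T(A)$ are $\pm1$, for instance if $A$ has Picard number one or three, then $\Kum_{n-1}(A)$ and $\Kum_{n-1}(\widehat A)$ are not derived equivalent.
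\end{enumerate}
\end{mainthm}

\end{document}
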